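\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\D{{\mathbb{D}}}
\def\HH{{\mathbb{H}}}
\def\O{{\mathcal{O}}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title{On common limits of K\"ahler--Einstein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two simply connected $4$-manifolds which are homeomorphic but not diffeomorphic can carry K\"ahler--Einstein metrics converging, without collapse, to the same orbifold. Arbitrarily many smooth structures on one topological manifold are linked in this way. We also determine, up to commensurability, how the fundamental group can differ between two sequences of negative K\"ahler--Einstein surfaces with a common limit: there are six possible classes, and any two of them occur together. In particular, one sequence can be simply connected while the other has fundamental group of exponential growth.
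\end{abstract}

\tableofcontents

\section{Introduction}

Closed Riemannian manifolds of a given dimension, with sectional curvature and volume bounded below and diameter bounded above, are homeomorphic as soon as they are close enough in the Gromov--Hausdorff distance. This is Perelman's stability theorem (see \cite{Kap07}). Part of it survives for Ricci curvature. Cheeger and Colding \cite{CC97} proved that a noncollapsed sequence with a lower Ricci bound is eventually diffeomorphic to its limit when the limit is a smooth Riemannian manifold. Anderson \cite{And90} showed that only finitely many fundamental groups occur under the corresponding bounds, and Cheeger and Naber \cite{CN15} proved diffeomorphism finiteness in dimension $4$ for two-sided Ricci bounds. Pan \cite[Questions 1.3 and 1.5]{Pan25} asked whether a noncollapsed Ricci limit determines the fundamental group of the sequence. Brena \cite{Bre25} answered no, with the groups $1$ and $\Z/2$ in dimension $4$.

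Bellati and Bustamante \cite{BB26} took up the stability problem for Einstein, and in particular K\"ahler--Einstein, $4$-manifolds. They constructed Ricci-flat metrics on $K3$ and on Enriques surfaces with the same flat limit, and a second Ricci-flat pair with groups $\Z/2$ and $(\Z/2)^2$. They also proved that $b_2^+$ is stable for locally K\"ahler sequences inducing the same orientation on the limit. In the four-dimensional examples of \cite{Bre25,BB26} the two manifolds are told apart by finite fundamental groups. These works leave open whether the limit determines the smooth structure once the homeomorphism type is fixed, and whether it determines the fundamental group up to finite index. They also do not describe what happens for negative Einstein constant, which is the case of all but finitely many deformation types of K\"ahler--Einstein surfaces. (For diffeomorphism stability under a lower sectional curvature bound, with examples in dimension $7$, see \cite{Diff26}.)

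In this paper we answer both questions in the negative, using K\"ahler--Einstein surfaces with $\Ric=-g$. For an odd divisor $n$ of a positive integer $m$, let $X_{m,n}$ be a double cover of a $K3$ surface with a primitive polarization $H$ of degree $4n^2$, branched along a smooth curve in $|2(m/n)H|$. For fixed $m$ these manifolds are simply connected, homeomorphic, and pairwise not diffeomorphic. We prove that, for each $n$, one orbifold is a limit of K\"ahler--Einstein metrics both on $X_{m,1}$ and on $X_{m,n}$ (Theorem \ref{exotic}). The smallest pair is homeomorphic to $43\,\C\P^2\#147\,\overline{\C\P}{}^2$. To our knowledge, no exotic pair of $4$-manifolds with a common noncollapsed limit was known, even under a lower Ricci bound alone.

We also find all the ways in which the commensurability class of the fundamental group can jump (Theorem \ref{groups}). If two sequences of negative K\"ahler--Einstein surfaces have the same compact limit and different fundamental groups, then each group is commensurable with a product of two surface groups, genus $0$ and $1$ being allowed. This gives six classes, and every pair of them is realized. There are explicit examples in which one group is trivial and the other is virtually $\Z^4$, or virtually a product of two hyperbolic surface groups (Corollary \ref{trivial}).

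All the limits are quotients $(C\times D)/G$ of products of hyperbolic curves. Such an orbifold is K\"ahler for a second complex structure, that of $(C\times\overline D)/G$, and the point is to choose the data so that both complex surfaces have $\Q$-Gorenstein smoothings. The two fillings of the cone over the lens space $L(4,1)$ are already the source of the jump in \cite{Bre25}, and complex structures of opposite orientations on a flat orbifold are used in \cite{BB26}. Conjugating one factor of a product is a familiar device in the topology of surfaces (see e.g. \cite{Kot92}). The exotic pairs come from a different, global, effect. Their limit has only nodes, and conjugating one factor changes a congruence between the two canonical classes $K_C$ and $K_D$ in the cohomology of the quotient.

Section \ref{limits} collects what we need about smoothings and metric limits, and obtains the list of possible groups. In Section \ref{realization} we realize all pairs in that list by covers of the quadric. Section \ref{K3}, which is independent of Section \ref{realization}, constructs the exotic pairs.

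\subsubsection*{Notation}

\begin{itemize}
\item A \emph{KE surface} is a smooth connected complex projective surface $X$ with $K_X$ ample, together with its unique K\"ahler metric satisfying $\Ric=-g$. Its volume is $2\pi^2K_X^2\geq 2\pi^2$.

\item Limits are Gromov--Hausdorff limits, and they are assumed compact. Thus a convergent sequence of KE surfaces has bounded diameter and does not collapse.

\item Two closed smooth $4$-manifolds are \emph{adjacent} if each underlies a sequence of KE surfaces, and the two sequences have the same limit.

\item For a surface $W$ with quotient singularities, $W^\circ$ is its smooth locus. At a singular point $p$ we have $W\simeq\C^2/G_p$ locally, with $G_p$ acting freely outside the origin, and we put $G_p^0=G_p\cap\SL_2(\C)$.

\item A \emph{$\Q$-Gorenstein smoothing} of $W$ is a flat projective family $\mathcal W\to\D$ over a disc, with $W_0=W$, with $W_t$ smooth for $t\neq0$, and with $K_{\mathcal W}$ $\Q$-Cartier. We shrink $\D$ freely. If $K_W$ is ample then so is $K_{W_t}$.

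\item $\Pi_g$ is the fundamental group of the closed orientable surface of genus $g\geq 0$. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\item $\HH$ is the hyperbolic plane of curvature $-1$, $\overline D$ is the conjugate of a complex curve $D$, and $Q=\P^1\times\P^1$.
\end{itemize}

\section{Limits with two fundamental groups}\label{limits}

Limits of KE surfaces correspond to $\Q$-Gorenstein smoothings of surfaces with quotient singularities. The metric limit, however, need not remember the complex structure. In this section we locate the ambiguity, and we compute its effect on the fundamental group.

\subsection{Smoothings and limits}

The analytic input for all our examples is the following.

\begin{theorem}[Song]\label{song}
Let $W$ be a normal projective surface with quotient singularities and $K_W$ ample, and let $g$ be an orbifold K\"ahler metric on $W$ with $\Ric=-g$. If $\mathcal W\to\D$ is a $\Q$-Gorenstein smoothing of $W$, then the KE surfaces $W_t$ converge to $(W,g)$ as $t\to0$.
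\end{theorem}

This is \cite[Theorem 1.2]{Song17} for a log terminal central fibre. Its hypothesis that $\mathcal W$ be canonical holds by \cite[\S3]{KSB88}. The limit is homeomorphic to $W$, hence compact, and it is the metric completion of $W^\circ$ (see also \cite[Theorem 1.1]{SSW20}). The K\"ahler--Einstein current appearing there is that of $g$, by uniqueness, since $g$ has bounded local potentials. For smoothings satisfying a non-degeneracy condition, the metrics had been constructed by gluing by Biquard and Rollin \cite{BR15}.

The converse follows from known compactness theorems, as for del Pezzo surfaces in \cite[\S2]{OSS16}. It is not needed for the examples.

\begin{proposition}\label{converse}
Let $X_i$ be KE surfaces with limit $O$. Then $O$ is an Einstein orbifold with isolated singularities. After passing to a subsequence, there is a parallel orthogonal complex structure making $O$ a normal projective surface $W$, and all $X_i$ are diffeomorphic to the general fibre of a $\Q$-Gorenstein smoothing of $W$.
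\end{proposition}

\begin{proof}
The diameters are bounded, so the volumes are bounded by Bishop's inequality, and we may assume that $K_{X_i}^2$ is constant. Noether's inequality bounds the Euler numbers, and hence the $L^2$ norms of the curvature. By \cite{And89,BKN89,Tia90}, a subsequence converges to a K\"ahler--Einstein orbifold with isolated singularities and the same volume. By \cite[Theorem 1.2 and \S4]{DS14}, along a further subsequence, suitable pluricanonical images $X_i\subset\P^N$ converge as cycles to a normal surface $W$, and there is a homeomorphism $O\to W$ which is holomorphic on the smooth locus. By normality it is an isomorphism. Thus $K_W$ is ample, and $K_W^2=K_{X_i}^2$ by the equality of volumes.

Let $T$ be minimal among the Zariski closed subsets of the Chow variety which contain $[X_i]$ for infinitely many $i$, and discard the other indices. Then $T$ is irreducible and contains $[W]$. Over a dense open set $T^\circ$ the cycles form a smooth family of surfaces with ample canonical class. By minimality, $T^\circ$ contains almost all the $[X_i]$. Take a smooth curve mapping to $T$ through $[W]$ and meeting $T^\circ$, and extend the family flatly over it. The fibre over $[W]$ is generically reduced with normal support, so it is $W$ by Hironaka's lemma \cite[III.9.11]{Har77}. Finally, a flat projective family of log terminal surfaces with ample canonical class over a smooth curve is $\Q$-Gorenstein if $K^2$ is constant \cite[Theorem 5.1]{Kol23}.
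\end{proof}

\begin{lemma}\label{vankampen}
Let $X$ be the general fibre of a $\Q$-Gorenstein smoothing of a projective surface $W$ with quotient singularities. Then $\pi_1(X)$ is the quotient of $\pi_1(W^\circ)$ by the normal closure of the images of the groups $G_p^0$. Moreover $G_p^0\neq1$ for every singular point $p$.
\end{lemma}

\begin{proof}
The manifold $X$ is obtained from $W$ by replacing a cone neighbourhood of each $p$ with the Milnor fibre $M_p$, whose boundary is $S^3/G_p$. By \cite[\S3]{KSB88}, the local smoothing is the quotient of a smoothing of $\C^2/G_p^0$ by the group $G_p/G_p^0$, acting freely outside the origin. The germ $\C^2/G_p^0$ is a hypersurface in $\C^3$, so its Milnor fibre is simply connected. Hence $\pi_1(\partial M_p)\to\pi_1(M_p)$ is the projection $G_p\to G_p/G_p^0$, and van Kampen's theorem gives the first claim. If $G_p^0$ were trivial, then $G_p$ would act freely on a closed ball, which is impossible.
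\end{proof}

\subsection{Bidisk orbifolds}\label{bidisk}

A \emph{bidisk orbifold} is a quotient $O=(\HH\times\HH)/\Gamma$, where $\Gamma\subset\PSL_2(\R)^2$ is a cocompact lattice whose nontrivial elements have at most isolated fixed points. The product metric satisfies $\Ric=-g$, and it is K\"ahler for both complex structures $J_\pm=(J,\pm J)$. We obtain two normal projective surfaces $W_+$ and $W_-$ with ample canonical class, which are equal as metric spaces. If an element of $\Gamma$ has eigenvalues $(\zeta,\xi)$ at a fixed point for $J_+$, then it has eigenvalues $(\zeta,\xi^{-1})$ for $J_-$.

The complement of a discrete closed set in $\HH\times\HH$ is simply connected, so $\pi_1(W_\pm^\circ)=\Gamma$. Theorem \ref{song} and Lemma \ref{vankampen} give the following.

\begin{corollary}\label{adjacent}
Suppose that $W_+$ and $W_-$ have $\Q$-Gorenstein smoothings, with general fibres $X_+$ and $X_-$. Then $X_+$ and $X_-$ are adjacent, with common limit $O$. We have $\pi_1(X_\pm)=\Gamma/\langle\Sigma_\pm\rangle$, where $\Sigma_\pm$ is the set of elements which have a fixed point and determinant $1$ at that point for $J_\pm$.
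\end{corollary}

In the examples, a finite group $G$ acts faithfully on two curves $C,D$ of genus at least $2$, and
$$W_+=(C\times D)/G,\qquad W_-=(C\times\overline D)/G$$
for the diagonal action. Then $\Gamma=\Delta_1\times_G\Delta_2$, where $\Delta_1,\Delta_2$ are the orbifold fundamental groups of $C/G$ and $D/G$.

The quotient of such a group by all its torsion was determined, up to finite index, by Bauer, Catanese, Grunewald and Pignatelli \cite{BCGP12}. We need a version of their theorem in which only part of the torsion is killed.

\begin{lemma}\label{torsion}
Let $\Delta_1,\Delta_2\subset\PSL_2(\R)$ be cocompact lattices, and let $\Gamma\subset\Delta_1\times\Delta_2$ be a subgroup of finite index which surjects onto both factors. Let $\Sigma\subset\Gamma$ be a conjugation invariant set of elements of finite order, with projections $\Sigma_i\subset\Delta_i$. Then $T_i=\Delta_i/\langle\Sigma_i\rangle$ contains some $\Pi_g$ with finite index, and $\Gamma/\langle\Sigma\rangle$ is commensurable with $T_1\times T_2$.
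\end{lemma}

\begin{proof}
Put $N=\langle\Sigma\rangle$ and $N_i=\langle\Sigma_i\rangle$. The set $\Sigma_i$ is conjugation invariant in $\Delta_i$. Each of its elements is conjugate to a power of one of the finitely many elliptic generators $c$ in the standard presentation of $\Delta_i$. So a presentation of $T_i$ is obtained by replacing the order of each $c$ with
\begin{equation}\label{order}
\text{the index in $\langle c\rangle$ of the subgroup generated by $\langle c\rangle\cap\Sigma_i$.}
\end{equation}
Thus $T_i$ is the group of a closed orientable $2$-orbifold, and this proves the first claim.

The subgroup $R_1=\{r:(r,1)\in\Gamma\}$ is normal of finite index in $\Delta_1$. Define $R_2$ in the same way. For $(a,b)\in N$ and $r\in R_1$ we have $([a,r],1)\in N$, and so
$$[N_1,R_1]\times[N_2,R_2]\subset N\subset N_1\times N_2.$$
The set $\Sigma_i$ is a finite union of $R_i$-conjugacy classes, so its image in $N_i/[N_i,R_i]$ is finite. A finite conjugation invariant set of torsion elements generates a finite group (Dietzmann's lemma, \cite[14.5.7]{Rob96}). Hence $N$ has finite index in $N_1\times N_2$. It follows that $\Gamma/N\to T_1\times T_2$ has finite kernel and image of finite index.

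Pass to the centralizer of the kernel, and then to the preimage of a product of surface groups of finite index in its image. This gives a subgroup of finite index of $\Gamma/N$ which is a central extension of some $\Pi=\Pi_g\times\Pi_h$ by a finite abelian group $A$. Since $H_1(\Pi,\Z)$ is free, the class of the extension lies in $\operatorname{Hom}(H_2(\Pi,\Z),A)$. Let $d=|A|$, and let $\Pi'$ be the kernel of $\Pi\to H_1(\Pi,\Z/d)$. On each of the two factors, the maps induced by $\Pi'\subset\Pi$ on $H_1$ and on $H_2$ are divisible by $d$. By the K\"unneth formula the same holds for $H_2(\Pi',\Z)\to H_2(\Pi,\Z)$. So the extension splits over $\Pi'$, and $\Pi'$ embeds with finite index in $\Gamma/N$.
\end{proof}

\subsection{The possible groups}

\begin{theorem}\label{groups}
Let $X_i$ and $Y_i$ be two sequences of KE surfaces with the same limit $O$, such that $\pi_1(X_i)\not\simeq\pi_1(Y_i)$ for all $i$. Then $O$ is a singular bidisk orbifold and, for all large $i$, each of $\pi_1(X_i)$ and $\pi_1(Y_i)$ is commensurable with one of
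$$1,\qquad \Z^2,\qquad \Z^4,\qquad \Pi_2,\qquad \Z^2\times\Pi_2,\qquad \Pi_2\times\Pi_2.$$
Conversely, any two groups in this list are commensurable with the respective fundamental groups of two adjacent manifolds.
\end{theorem}

\begin{proof}
It is enough to prove the first statement along a subsequence of any given subsequence. Proposition \ref{converse} provides parallel orthogonal complex structures $J,J'$ on $O$, such that $X_i$ and $Y_i$ are diffeomorphic to general fibres of $\Q$-Gorenstein smoothings of $(O,J)$ and $(O,J')$. If $O$ were smooth, both groups would be $\pi_1(O)$. So $O$ is singular.

\vspace{0.2cm}
{\bf Equal orientations.} The K\"ahler forms of $J,J'$ are parallel sections of $\Lambda^+$. If they were independent, then $\Lambda^+$ would be flat and $O$ would be Ricci-flat. Hence $J'=\pm J$. Conjugating the complex structure does not change the subgroups $G_p^0$, so Lemma \ref{vankampen} gives $\pi_1(X_i)\simeq\pi_1(Y_i)$. This case does not occur.

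\vspace{0.2cm}
{\bf Opposite orientations.} Now $J$ and $J'$ commute, and the eigenspaces of $JJ'$ are two parallel oriented plane fields. By de Rham's theorem, the orbifold charts are locally products of oriented surfaces. Both factors have curvature $-1$, because $\Ric=-g$. So $O$ is a compact orbifold modelled on $(\PSL_2(\R)^2,\HH\times\HH)$. Such an orbifold is developable (see \cite[Ch.~13]{Thu80}), and therefore $O=(\HH\times\HH)/\Gamma$ is a bidisk orbifold.

By Lemma \ref{vankampen}, each of the two groups has the form $\Gamma/\langle\Sigma\rangle$, where $\Sigma$ is a conjugation invariant set of torsion elements and $\langle\Sigma\rangle\ne1$. If $\Gamma$ is irreducible, this quotient is finite by Margulis' normal subgroup theorem \cite[Ch.~IV]{Mar91}. If $\Gamma$ is reducible, its projections are cocompact lattices and it has finite index in their product. Then Lemma \ref{torsion} shows that the quotient is commensurable with some $\Pi_g\times\Pi_h$. All $\Pi_g$ with $g\geq2$ are commensurable with $\Pi_2$, and we get the list.

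\vspace{0.2cm}
The converse is Proposition \ref{allpairs} below.
\end{proof}

\section{Realizations by covers of the quadric}\label{realization}

Passing from $J_+$ to $J_-$ exchanges the singularity $A_3=\frac14(1,3)$ with the Wahl singularity $\frac14(1,1)$. A $\Q$-Gorenstein smoothing kills the whole local group of the first, and only its subgroup of order $2$ for the second. We now build surfaces in which these points can be placed with enough freedom, and smoothed all at once.

\subsection{Quotients by $(\Z/4)^k$}\label{data}

For $1\leq j\leq k$ and $\nu=1,2,3$, choose binary forms $a_{j\nu}(x)$ and $b_{j\nu}(y)$, of degrees $p_{j\nu}\geq0$ and $q_{j\nu}\geq0$. We assume that each of the products $\prod a_{j\nu}$ and $\prod b_{j\nu}$ has distinct real roots, that
$$p_{j1}+2p_{j2}+3p_{j3}\equiv0\pmod4,\qquad p_{j1}+p_{j3}>0,$$
and that the $q_{j\nu}$ satisfy the same conditions. Let $C$ and $D$ be the smooth models of the covers of $\P^1$ given by
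$$z_j^4=a_{j1}a_{j2}^2a_{j3}^3,\qquad\text{resp.}\qquad v_j^4=b_{j1}b_{j2}^2b_{j3}^3\qquad(1\leq j\leq k).$$
They are connected, and we assume that both have genus at least $2$. The generator $e_j$ of $G=(\Z/4)^k$ acts by $z_j\mapsto iz_j$ and $v_j\mapsto i^{-1}v_j$, and fixes the other coordinates. Let $W_\pm$ be as in Section \ref{bidisk}.

For odd $\nu$, a point of $C$ over a root of $a_{j\nu}$ has stabilizer $\langle e_j\rangle$, and $e_j$ acts on its tangent line by $i^{\nu}$. Over a root of $b_{j\nu}$ the same holds on $D$ with $i^{-\nu}$. For $\nu=2$ the stabilizer is $\langle 2e_j\rangle$. Hence the singular points of $W_+$ are those over the sets $\{a_{j\nu}=b_{j\mu}=0\}\subset Q$, with the same index $j$, and they are as follows:
\begin{equation}\label{table}
\begin{array}{c|c|c}
(\nu,\mu)&\text{singularity}&G_p^0\\ \hline
(1,1),\ (3,3)&A_3&\langle e_j\rangle\\
(1,3),\ (3,1)&\frac14(1,1)&\langle 2e_j\rangle\\
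\nu=2\text{ or }\mu=2&A_1&\langle 2e_j\rangle
\end{array}
\end{equation}

An abelian cover of $\P^1$ is determined by its local monodromies. Conjugation inverts them and fixes the real branch points. Therefore $W_-$ is the surface $W_+$ for the data in which $b_{j1}$ and $b_{j3}$ are exchanged for every $j$. The new data satisfy the same assumptions.

\begin{proposition}\label{smoothZ4}
Both $W_+$ and $W_-$ have $\Q$-Gorenstein smoothings.
\end{proposition}

\begin{proof}
It suffices to treat $W_+$. We write the equations of a $\Z/4$-cover \cite{Par91} in the form of Catanese's natural deformations of bidouble covers \cite{Cat84}.

Fix $j$ and omit it from the notation. Put $B_\nu=\O_Q(p_\nu,q_\nu)$ and $s_\nu=a_\nu b_\nu\in H^0(B_\nu)$. By our congruences, the classes
$$L_1=\tfrac14(B_1+2B_2+3B_3),\quad L_2=\tfrac12(B_1+B_3),\quad L_3=\tfrac14(3B_1+2B_2+B_3)$$
are integral. Let $w_\nu$ be the fibre coordinate on $L_\nu$. For parameters
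$$(\sigma_1,\sigma_3,\eta)\in H^0(B_1)\oplus H^0(B_3)\oplus H^0(B_2+L_2),$$
consider the $2\times2$ minors of
$$\begin{pmatrix}\sigma_1&w_2&w_3\\ w_2&\sigma_3&w_1\\ w_3&w_1&s_2w_2+\eta\end{pmatrix}.$$
Let $P$ be the sum over $j$ of the parameter spaces. The minors for all $j$ define a subscheme $\mathcal X$ of a vector bundle of rank $3k$ over $Q\times P$. Let $o\in P$ be the point at which $(\sigma_1,\sigma_3,\eta)=(s_1,s_3,0)$ for every $j$.

\vspace{0.2cm}
{\bf Local model.} Over an open set $U\subset Q$ trivializing the line bundles, define $\mathcal Y\subset U\times P\times\C^{3k}$ by the equations
$$u_1^2=\sigma_1,\qquad u_3^2=\sigma_3,\qquad u_0^2=s_2u_1u_3+\eta,$$
one triple for each $j$. The group $\{\pm1\}^k$ acts, with the $j$-th factor changing the sign of the $j$-th vector $(u_0,u_1,u_3)$. The quotient $\C^3/\pm1$ is the cone of symmetric $3\times3$ matrices with vanishing $2\times2$ minors, and the equations of $\mathcal Y$ are invariant. Hence
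$$\mathcal X|_U=\mathcal Y/\{\pm1\}^k,\qquad (w_1,w_2,w_3)=(u_3u_0,\,u_1u_3,\,u_1u_0),$$
compatibly with base change on $P$. The map $\mathcal Y\to U\times P$ is a tower of flat double covers. So $\mathcal X\to Q\times P$ is finite and flat. A point of $\mathcal Y$ with nontrivial stabilizer lies over $\{\sigma_1=\sigma_3=\eta=0\}$ for some $j$.

\vspace{0.2cm}
{\bf The general fibre.} The bundles $B_1$, $B_3$ and $B_2+L_2$ are globally generated. Differentiating the equations in the directions of $P$, we see that $\mathcal Y$ is smooth. So the general fibre of $\mathcal Y\to P$ is smooth. Three general sections of globally generated line bundles on a surface have no common zero, so the group acts freely on this fibre. Using a finite cover of $Q$, we conclude that the general fibre of $\mathcal X\to P$ is smooth.

\vspace{0.2cm}
{\bf The fibre over $o$.} The curve $\prod_{j,\nu}s_{j\nu}=0$ is reduced. Outside its finitely many singular points, at most one $s_{j\nu}$ vanishes, and it is then a local coordinate. There the equations $u_1^2=s_1$, $u_3^2=s_3$, $u_0^2=s_2u_1u_3$ define a smooth surface. Thus $\mathcal Y_o$ is a complete intersection with isolated singularities. It is normal, and so is $\mathcal X_o$. Where all $s_{j\nu}$ are invertible, the minors reduce to
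$$w_2=\frac{w_1^2}{s_2s_3},\qquad w_3=\frac{w_1w_2}{s_3},\qquad w_1^4=s_1s_2^2s_3^3.$$
The function field of $W_+$ has degree $4^k$ over that of $Q$, and it is generated by the products $z_jv_j$, which satisfy these quartic equations. Both surfaces are normal and finite over $Q$. Hence $\mathcal X_o\simeq W_+$.

\vspace{0.2cm}
Now restrict $\mathcal X$ to a small disc around $o$ in a general line of $P$. This is a projective smoothing of $W_+$. Since $\{s_1=s_3=0\}$ is finite, its total space is locally the quotient of a normal complete intersection by a finite group acting freely in codimension $1$. So it is $\Q$-Gorenstein.
\end{proof}

\subsection{Choice of degrees}

Let $T(r)=\langle c_1,\ldots,c_r\mid c_1^2,\ldots,c_r^2,\ c_1\cdots c_r\rangle$ be the orbifold group of the sphere with $r$ points of order $2$. The hyperelliptic cover shows that $T(2g+2)$ contains $\Pi_g$ with index $2$.

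\begin{lemma}\label{count}
The general fibre of a $\Q$-Gorenstein smoothing of $W_+$ has fundamental group commensurable with $T(r_1)\times T(r_2)$, where
$$r_1=\sum_{\nu\text{ odd},\ q_{j\nu}=0}p_{j\nu},\qquad r_2=\sum_{\nu\text{ odd},\ p_{j\nu}=0}q_{j\nu}.$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{torsion} to $\Sigma_+$, and we read the indices \eqref{order} from \eqref{table}. Let $c\in\Delta_1$ be the elliptic generator at a root of $a_{j\nu}$. Under the identification of $\langle c\rangle$ with the stabilizer in $G$, the set $\langle c\rangle\cap\Sigma_1$ is the union of the groups $G_p^0$, for $p$ over that root. Since $q_{j1}+q_{j3}>0$, it contains $2e_j$. So the index is $1$ if $\nu=2$. For odd $\nu$, the set contains $e_j$ exactly when $q_{j\nu}>0$, and otherwise the index is $2$. Hence $T_1=T(r_1)$, and in the same way $T_2=T(r_2)$.
\end{proof}

\begin{proposition}\label{allpairs}
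For any integers $g_+,h_+,g_-,h_-\geq0$ there are adjacent manifolds $X_+$ and $X_-$ such that $\pi_1(X_\pm)$ is commensurable with $\Pi_{g_\pm}\times\Pi_{h_\pm}$.
\end{proposition}

\begin{proof}
Take $k=2$ and the degrees
$$\begin{array}{c|c|c}
j&(p_{j1},p_{j2},p_{j3})&(q_{j1},q_{j2},q_{j3})\\ \hline
1&(2g_-+2,\ \epsilon,\ 2g_++2)&(4,0,0)\\
2&(4,0,0)&(2h_-+2,\ \epsilon',\ 2h_++2)
\end{array}$$
where $\epsilon,\epsilon'\in\{0,1\}$ are congruent to $g_++g_-$ and $h_++h_-$ modulo $2$. The conditions of Section \ref{data} hold, and both curves have genus at least $2$ by Hurwitz' formula. By Proposition \ref{smoothZ4} and Corollary \ref{adjacent}, the smoothings $X_\pm$ of $W_\pm$ exist and are adjacent. For $W_+$, Lemma \ref{count} gives $(r_1,r_2)=(2g_++2,2h_++2)$. For $W_-$ the triples in the last column are reversed, and it gives $(r_1,r_2)=(2g_-+2,2h_-+2)$.
\end{proof}

This completes the proof of Theorem \ref{groups}. One of the two groups can be trivial, and not just finite.

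\begin{corollary}\label{trivial}
For $d,e\geq1$, let $X_+$ be a cyclic cover of $Q$ of degree $4$, branched along a smooth curve of bidegree $(4d,4e)$. Then $X_+$ is simply connected, and it is adjacent to a manifold $X_-$ whose fundamental group is commensurable with $\Pi_{2d-1}\times\Pi_{2e-1}$.
\end{corollary}

\begin{proof}
A simple cyclic cover of a smooth projective surface, branched along a smooth ample curve, has the same fundamental group as its base \cite{Cor81}. So $X_+$ is simply connected. Take $k=1$, with degrees $(4d,0,0)$ and $(4e,0,0)$. The curves have genera $6d-3$ and $6e-3$. The surface $W_+$ is $w^4=a_{11}(x)b_{11}(y)$, and moving its branch curve smooths it to a surface deformation equivalent to $X_+$. The surface $W_-$ is smoothable by Proposition \ref{smoothZ4}, and for it $(r_1,r_2)=(4d,4e)$.
\end{proof}

\begin{remark}
For $d=e=1$ the limit has $16$ singular points, of type $A_3$ on $W_+$ and $\frac14(1,1)$ on $W_-$. Both smoothings have $K^2=8$, one is simply connected, and the group of the other is virtually $\Z^4$. Deformations of quotients of a product of two curves of genus $3$ by $\Z/4$ were studied by Lee and Polizzi \cite{LP12}, who recovered Todorov surfaces from them.
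\end{remark}

\section{Exotic pairs from $K3$ surfaces}\label{K3}

Let $m$ be a positive integer, let $n$ be an odd positive divisor of $m$, and put $\ell=m/n$. A \emph{surface of type $(m,n)$} is a double cover $f\colon X\to S$ branched along a smooth curve $B\in|2\ell H|$, where $S$ is a $K3$ surface and $H$ is a primitive ample class with $H^2=4n^2$. The moduli space of polarized $K3$ surfaces of a given degree is irreducible \cite[Ch.~6]{Huy16}, and $h^0(2\ell H)$ is constant on it. So these surfaces form a connected family. We denote by $X_{m,n}$ the underlying smooth manifold.

\begin{theorem}\label{exotic}
Fix $m$, and let $n$ run over its odd divisors.
\begin{enumerate}
\item[$(1)$] The manifolds $X_{m,n}$ are simply connected and homeomorphic, and no two of them are diffeomorphic.
\item[$(2)$] Each $X_{m,n}$ is adjacent to $X_{m,1}$. The common limit is a bidisk orbifold with $8m^2+32$ singular points, all of type $\R^4/\pm1$.
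\end{enumerate}
\end{theorem}

Part (1) is an instance of the classical use of the divisibility of the canonical class \cite{FMM87}, and it is checked in Section \ref{topology}. Part (2) is proved in Sections \ref{kummer} and \ref{double}.

\subsection{Topology of the double covers}\label{topology}

\begin{proof}[Proof of Theorem \ref{exotic}(1)]
The surface $X$ is simply connected by \cite{Cor81}. The double cover formulas give $K_X=\ell f^*H$, which is ample, and
$$K_X^2=8m^2,\qquad \chi(\O_X)=2m^2+4.$$
Hence $b_2^+=4m^2+7$ and $b_2^-=12m^2+39$.

We claim that $f^*H$ is primitive. It is enough to show that $f^*$ is injective on $H^2(S,\Z/p)$ for each prime $p$. For odd $p$ this follows from $f_*f^*=2$. For $p=2$, triangulate $S$ with $B$ as a subcomplex. With coefficients in $\Z/2$ there is an exact sequence of chain complexes
$$0\to C_*(S,B)\to C_*(X)\xrightarrow{f_*}C_*(S)\to0,$$
where the first map sends a simplex not contained in $B$ to the sum of its two lifts. As $S$ is simply connected and $B$ is connected, $H_1(S,B;\Z/2)=0$. So $f_*$ is surjective on $H_2$, and the claim follows by duality.

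Thus $K_X$ has divisibility exactly $m/n$. Since $n$ is odd, $X$ is spin if and only if $m$ is even. The intersection form is indefinite, and its rank, signature and parity depend only on $m$. By Freedman's theorem \cite{Fre82}, so does the homeomorphism type.

The signature is not zero, so a diffeomorphism between two of these surfaces preserves the orientation. An orientation preserving diffeomorphism between minimal surfaces of general type preserves the canonical class up to sign \cite{FM97}. So it preserves $m/n$.
\end{proof}

\subsection{Two Kummer surfaces}\label{kummer}

Let $E=\C/\Z[i]$, and let $G_0$ be the group of order $2n^2$ formed by the maps $z\mapsto\pm z+c$ with $c\in E[n]$. The quotient $\psi\colon E\to E/G_0=\P^1$ is $z\mapsto\wp(nz)$, and it has four branch points. Using diagonal actions, put
$$A_+=(E\times E)/E[n],\qquad A_-=(E\times\overline E)/E[n],$$
and
$$Z_+=(E\times E)/G_0=A_+/\pm1,\qquad Z_-=(E\times\overline E)/G_0=A_-/\pm1.$$
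These are Kummer surfaces with $16$ nodes. The two projections define finite maps $\Phi\colon Z_\pm\to Q$ of degree $2n^2$. On the minimal resolution $S_\pm$ we get two elliptic fibrations, whose fibre classes satisfy $F_1^2=F_2^2=0$ and $F_1F_2=2n^2$. The pull-back $M=F_1+F_2$ of $\O_Q(1,1)$ has $M^2=4n^2$.

The difference between the two signs is that the identification of $E[n]$ with $\overline E[n]$ inverts the Weil pairing, as in the gluing construction of Frey and Kani \cite{FK91}.

\begin{lemma}\label{divisibility}
On $S_+$ the class $M$ is primitive. On $S_-$ we have $M=nH$, with $H$ primitive and $H^2=4$.
\end{lemma}

\begin{proof}
The map $(z,w)\mapsto(\alpha,\beta)=(nz,w-z)$ identifies the real torus underlying $A_\pm$ with $\R^4/\Z^4$, where $\alpha=\alpha_1+i\alpha_2$ and $\beta=\beta_1+i\beta_2$. The two projections to $E/E[n]\simeq E$ become $\alpha$ and $\alpha+n\beta$. So their fibre classes on $A_\pm$ are
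$$\phi_1=d\alpha_1\wedge d\alpha_2,\qquad \phi_2=\pm(d\alpha_1+n\,d\beta_1)\wedge(d\alpha_2+n\,d\beta_2).$$
Let $\tau\colon H^2(A_\pm,\Z)\to H^2(S_\pm,\Z)$ be the pull-back to the blow-up of $A_\pm$ at its $2$-torsion points, followed by the push-forward to $S_\pm$. It satisfies $\tau(x)\tau(y)=2xy$. A general fibre on $A_\pm$ maps isomorphically to a fibre on $S_\pm$, so $\tau(\phi_i)=F_i$.

On $A_-$ the class $\phi_1+\phi_2$ is divisible by $n$. Hence $M=nH$ with $H^2=4$, and $H$ is primitive because the $K3$ lattice is even. On $A_+$ we have $(\phi_1+\phi_2)\cdot(d\beta_1\wedge d\beta_2)=2$. So $M$ has intersection number $4$ with an integral class, and no odd prime divides it. Nor is it divisible by $2$, since $(M/2)^2=n^2$ is odd.
\end{proof}

\begin{lemma}\label{smoothK3}
Let $Z$ be one of $Z_\pm$, and $S$ its minimal resolution. There is a flat family $\mathcal Z\to\D$ with central fibre $Z$, and a finite map $\mathcal Z\to Q\times\D$ extending $\Phi$, with the following property. For $t\neq0$ the fibre $Z_t$ is a smooth $K3$ surface, and $M_t=\Phi_t^*\O_Q(1,1)$ has the same square and divisibility as $M$.
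\end{lemma}

\begin{proof}
By the local Torelli theorem, the deformations of $S$ in which $F_1,F_2$ stay of type $(1,1)$ are parametrized by an open subset of the smooth period quadric in $\P(\langle F_1,F_2\rangle^\perp\otimes\C)$. An integral class outside $\Q F_1+\Q F_2$ is of type $(1,1)$ only on a proper hyperplane section. Choose a disc through $[S]$ contained in none of these countably many sections, and let $\mathcal S\to\D$ be the family over it. For all but countably many $t$, the classes $F_1,F_2$ span $\operatorname{Pic}(S_t)\otimes\Q$.

The line bundles $F_i$ extend to $\mathcal S$. They are elliptic pencils on $S$, so $h^0(F_i)=2$ and $h^1(F_i)=0$. Hence their sections extend too and, after shrinking $\D$, define a morphism $\Psi\colon\mathcal S\to Q\times\D$. A curve contracted by $\Psi_t$ is orthogonal to $F_1$ and $F_2$. These span a nondegenerate plane, so there is no such curve for very general $t$. The set of $t$ for which $\Psi_t$ is not finite is analytic, by properness. We may therefore assume that it is $\{0\}$.

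Let $\mathcal S\to\mathcal Z\to Q\times\D$ be the Stein factorization. Then $\mathcal Z$ is flat over $\D$, and $Z_t=S_t$ for $t\ne0$. Nodes are rational singularities, so $R^1\Psi_{0*}\O_S=0$. From the sequence
$$0\to\O_{\mathcal S}\xrightarrow{\ t\ }\O_{\mathcal S}\to\O_S\to0$$
and Nakayama's lemma we get $R^1\Psi_*\O_{\mathcal S}=0$ along $t=0$. The same sequence then gives
$$\Psi_*\O_{\mathcal S}/t\,\Psi_*\O_{\mathcal S}=\Psi_{0*}\O_S=\Phi_*\O_Z.$$
So $Z_0=Z$. Finally, $M_t$ is the parallel transport of $M$ in the smooth family $\mathcal S$.
\end{proof}

\subsection{The common limit}\label{double}

\begin{proof}[Proof of Theorem \ref{exotic}(2)]
{\bf Step 1. The orbifold.} Choose $2\ell$ distinct points of $\P^1$ which are not branch points of $\psi$, and let $C_0\to\P^1$ be the double cover branched at them. The curve $C=E\times_{\P^1}C_0$ is a double cover of $E$ branched at $4\ell n^2$ points. So it is smooth and connected, of genus $2\ell n^2+1\geq3$. The group $G=G_0\times\Z/2$ acts faithfully on it. We take the bidisk orbifold $O$ with
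$$W_+=(C\times C)/G,\qquad W_-=(C\times\overline C)/G.$$

We have $C\times C=(E\times E)\times_Q(C_0\times C_0)$, with $G_0$ acting on the first factor and $\Z/2$ on the second. Taking invariants gives
$$W_+=Z_+\times_Q\big((C_0\times C_0)/(\Z/2)\big).$$
The last factor is the double cover of $Q$ branched along the $2\ell+2\ell$ rulings given by the chosen points. The same argument applies to $W_-$. Hence, for either sign, $W_\pm$ is the double cover
$$w^2=\Phi^*s_0$$
of $Z_\pm$, where $s_0\in H^0(\O_Q(2\ell,2\ell))$ defines those rulings.

The nodes of $Z_\pm$ are not on the branch curve, so they give $32$ nodes of $W_\pm$. The map $\Phi$ is \'etale over the $4\ell^2$ crossings of the rulings, and these give $4\ell^2\cdot2n^2=8m^2$ further nodes. There are no other singular points, because the nontrivial stabilizers on $C$ are subgroups of order $2$ of $G_0$ over the branch points of $\psi$, and the factor $\Z/2$ over the chosen points.

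\vspace{0.2cm}
{\bf Step 2. The smoothings.} Fix a sign, and take the family $\mathcal Z$ of Lemma \ref{smoothK3}. Choose $t_0\neq0$ in $\D$. By Bertini's theorem there is $s\in H^0(\O_Q(2\ell,2\ell))$ such that $\Phi_{t_0}^*s$ defines a smooth curve. Let $\mathcal W\to\mathcal Z$ be the double cover
$$w^2=\Phi_t^*\Big(s_0+\frac{t}{t_0}(s-s_0)\Big).$$
It is flat over $\D$, it is finite over $Q\times\D$, and its central fibre is $W_\pm$. The set of $t$ with singular fibre is analytic and does not contain $t_0$, so it is discrete. After shrinking $\D$ we have a projective smoothing of $W_\pm$. Its total space is Gorenstein, since $W_\pm$ has only nodes.

\vspace{0.2cm}
{\bf Step 3. The general fibres.} For $t\ne0$, the surface $W_t$ is a double cover of the $K3$ surface $Z_t$, branched along a smooth curve in $|2\ell M_t|$. The class $M_t$ is ample because $\Phi_t$ is finite. Now we use Lemma \ref{divisibility}. For $W_+$, the class $M_t$ is primitive of square $4n^2$, and so $W_t$ is of type $(m,n)$. For $W_-$, we have $2\ell M_t=2mH_t$ with $H_t$ primitive of square $4$, and so $W_t$ is of type $(m,1)$. By Corollary \ref{adjacent}, both families converge to $O$.
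\end{proof}

\begin{corollary}
For every $k$ there is a closed simply connected topological $4$-manifold with $k+1$ pairwise non-diffeomorphic smooth structures, each carrying a connected family of K\"ahler--Einstein metrics with $\Ric=-g$, such that the union of the Gromov--Hausdorff closures of the families is connected. All the metrics have the same volume.
\end{corollary}

\begin{proof}
Take $m=3^k$ and $n=1,3,\ldots,3^k$. The K\"ahler--Einstein metric varies continuously in a smooth family, so the surfaces of type $(m,n)$ give a connected set of metric spaces. By Theorem \ref{exotic} and its proof, the closure of each of these sets meets the closure of the set for $n=1$. The volume is $16\pi^2m^2$.
\end{proof}

\begin{remark}
For $m=3$ the two surfaces are the double cover of a quartic in $\P^3$ branched along its intersection with a sextic, and the double cover of a $K3$ surface of degree $36$ in $\P^{19}$, embedded by a primitive class, branched along its intersection with a quadric. Both have $K^2=72$ and $\chi=22$, and are homeomorphic to $43\,\C\P^2\#147\,\overline{\C\P}{}^2$. Their canonical classes have divisibility $3$ and $1$, and the common limit has $104$ singular points.
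\end{remark}

\end{document}
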